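\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\e}{\varepsilon}
\newcommand{\Ot}{\widetilde O}
\newcommand{\G}{\Gamma}
\newcommand{\om}{\omega}
\newcommand{\vt}{\vartheta}
\newcommand{\vp}{\varphi}
\newcommand{\W}{\mathcal W}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}

\begin{document}
\title{Global Arnold diffusion in the spatial circular restricted\\ three and four body problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Arnold diffusion in the spatial circular restricted three body problem and in the spatial equilateral restricted four body problem, for all masses and on every level of the Jacobi integral. On each level the angular momentum of the massless body can be made to visit any prescribed sequence of sufficiently large values. For large Jacobi constant this drives the inclination from nearly zero to nearly ninety degrees and back, across the critical inclination. The orbits are built from nearly parabolic passages, whose dependence on the phase of the primaries is exponentially small. We show that the first harmonic of this dependence vanishes at a complex value of the argument of pericenter, and that this zero rules out every barrier to the drift. A shooting argument, which needs no transversality, then produces the orbits. No numerical computation is used.
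\end{abstract}

\section{Introduction}

This paper shows that a massless body, moving in space under the attraction of rigidly rotating primaries, can change its angular momentum by an unbounded amount and turn its orbital plane through almost a right angle. We have two systems in mind. The circular restricted three body problem (CRTBP) has two primaries. The equilateral restricted four body problem (CRFBP) has three, at the vertices of Lagrange's triangle. In a rotating frame both are autonomous systems with three degrees of freedom. This is the first dimension in which invariant tori fail to separate an energy level, so that one expects the drift of actions discovered by Arnold \cite{Ar}.

Chaotic motions are known in both problems. Guardia, Mart\'in and Seara \cite{GMS} found them in the planar CRTBP for all masses and large Jacobi constant. Kepley and Mireles James \cite{KM} gave a computer assisted proof in the planar CRFBP. Murray and Mireles James \cite{MM} did the same for out of plane orbits of the CRFBP, for two choices of the masses and one energy for each. These results do not say how far an orbit can travel in its energy level.

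For the spatial CRTBP, Delshams, Gidea and Rold\'an \cite{DGR} describe a diffusion mechanism near $L_1$ whose hypotheses are checked numerically. Complete proofs have been given in other models, among them the hierarchical four body problem \cite{CFG} and the planar \emph{elliptic} restricted problem. The latter is treated in \cite{DKRS} for small mass ratio and eccentricity, in \cite{CG} with computer assistance, and in \cite{GPS,GP} for unequal masses and small eccentricity. Recently Hu and Wu \cite{HW} constructed horseshoes in that problem for all masses and all eccentricities in $(0,1)$. They announce companion papers, which we have not seen, on unbounded growth of the angular momentum in the planar and spatial elliptic problems. All these results on elliptic problems exclude the circular case, where the Jacobi integral constrains the motion.

Here we treat the circular problems, with no condition on the masses or on the Jacobi constant. Our main results are Theorems \ref{thm:main} and \ref{thm:app}. \emph{On every Jacobi level, the length of the angular momentum follows any prescribed sequence of sufficiently large values along some orbit. If the Jacobi constant is large, the inclination can be moved at will between $\delta$ and $\pi/2-\delta$, for any given $\delta>0$.}

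The orbits are those of comets with very long periods. Each passage near the primaries changes the angular momentum and the argument of pericenter by a map which, up to exponentially small terms, conserves a function $K$. The first harmonic $F$ of these terms lets us raise or lower $K$, provided that $|F|$ is not constant along a level curve of $K$. We never compute $F$ in the real domain. Instead we find a zero of $F$ on each \emph{complexified} level curve, which is incompatible with $|F|$ being nearly constant on a real arc. Two further difficulties are the real zeros of $F$, where control of the phase may be lost, and the separatrix of $K$ at the critical inclination $\cos^2\iota=1/5$.

Several tools are borrowed. Orbits with a jump are used as in Lin's method \cite{Lin}. Transporting the splitting through complex time follows \cite{Sa,GMS,GPS}, and a radial Green's function like ours appears in \cite{HW}. Playing two scattering maps against each other goes back to Moeckel \cite{Mo} and is used in \cite{DKRS,GPS}. We also use Neishtadt's averaging theorem \cite{Ne} and Vinti's integrable potential \cite{Vi}.

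The paper is arranged as follows. The next two subsections fix the equations and coordinates, and Section \ref{sec:back} collects background. Section \ref{sec:setup} studies a single parabolic passage, and Section \ref{sec:avg} studies $K$ and $F$. In Section \ref{sec:steer} we construct true orbits. The main theorems are stated and proved in Section \ref{sec:app}. Two longer estimates are placed in the appendices.

\subsection{The spatial circular restricted problems}

The primaries have masses $m_j>0$ with $\sum m_j=1$. In a frame rotating with unit angular velocity they rest at points $a_j=|a_j|e^{i\alpha_j}$ of the horizontal plane, with $\sum m_ja_j=0$. The Hamiltonian is
\[
\mathcal H=\tfrac12|p|^2-(q_1p_2-q_2p_1)-\sum_j\frac{m_j}{|q-a_j|},
\]
and the Jacobi constant is $\mathcal C=-2\mathcal H$. We write $\Theta=\mathcal C/2$ and $M_n=\sum m_j|a_j|^n$. Our only assumption on the primaries is the following.
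\begin{itemize}
\item[(A)] For some $k\ge1$ the mass distribution is invariant under rotation by $2\pi/k$, and $\sum_{|a_j|=\varrho}m_ja_j^k\neq0$ for some $\varrho>0$.
\end{itemize}
We check in Section \ref{sec:app} that the CRTBP and the CRFBP always satisfy (A).

\subsection{Polar-nodal coordinates}

Let $r=|q|$, $R=\dot r$, $G=|q\times p|$ and $H=q_1p_2-q_2p_1$. The inclination $\iota$ is given by $\cos\iota=H/G$. Let $\Omega$ be the longitude of the node, and $\vt$ the angle from the node to $q$. The pairs $(r,R)$, $(\vt,G)$, $(\Omega,H)$ are canonical, and $\mathcal H=E-H+W$, where
\begin{gather*}
E=\frac{R^2}2+\frac{G^2}{2r^2}-\frac1r,\qquad
W=\frac1r-\sum_j\frac{m_j}{(r^2-2r|a_j|c_j+|a_j|^2)^{1/2}},\\
c_j=\cos\vt\cos(\Omega-\alpha_j)-\frac HG\sin\vt\sin(\Omega-\alpha_j).
\end{gather*}
Note that $W=O(r^{-3})$, and that on the level $\mathcal C$ we have
\begin{equation}\label{eq:jac}
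H=\Theta+E+W .
\end{equation}
The osculating argument of pericenter is $\om=\arg\big((G^2/r-1-iGR)e^{i\vt}\big)$.

\section{Background}\label{sec:back}

\subsection{Conventions}

Fix $\delta\in(0,\pi/2)$ and put $N_c=\sqrt5\,|\Theta|$. We study angular momenta near a large number
\[
N\in N_c+\mathbb Z,\qquad |\Theta|\le N\cos\delta,
\]
and call this range the \emph{window} at $N$. Constants $c,C$, and those in $O(\cdot)$, depend only on the primaries and $\delta$. Put
\[
\e=e^{-kN^3/3}.
\]
We write $X=\Ot(Y)$ if for each $\eta>0$ we have $|X|\le\e^{-\eta}Y$ for large $N$, uniformly in $\Theta$ and in the orbits considered. Parameters range over
\[
\mathcal D=\{(\G,\om):|\G-N|\le10,\ |\IM\om|\le\log N\},
\]
and we set $\zeta=e^{i\om}$, $Z=\max(|\zeta|,1/|\zeta|)$. Cauchy estimates shrink $\mathcal D$ by a small fixed amount, which we do not record.

\subsection{Interpolation of a near identity map by a flow}

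A function $L(\G,\om)$ \emph{generates} the map $(\G,\om_-)\mapsto(G_+,\om)$ defined by
\begin{equation}\label{eq:gen}
G_+=\G-\partial_\om L,\qquad \om=\om_-+\partial_\G L .
\end{equation}
We need Neishtadt's theorem \cite{Ne} on a wide strip, so we include a proof.

\begin{lemma}[Interpolating Hamiltonian]\label{lem:nei}
Let $L$ be holomorphic on $\mathcal D$, real on real points, $\pi$-periodic in $\om$, and bounded by a small number $\eta$. On a slightly smaller domain there is $K=L+O(\eta^2)$, with the same symmetries, whose time one map is within $e^{-c/\eta}$ of the map generated by $L$.
\end{lemma}

\begin{proof}
Suppose $|\nabla K|\le C\eta$ and $|D^2K|$ is small. The trajectory of $K$ with initial action $\G$ and final angle $\om$ stays within $C\eta$ of $(\G,\om)$. The time one map is generated by $\mathcal G(K)=\int_0^1(K-(G-\G)\dot\om)\,dt$. The first variation of $\mathcal G$ is the integral of $\delta K$ along the trajectory. By the Cauchy estimate, $\mathcal G-\mathrm{id}$ therefore has Lipschitz constant $C\eta/\sigma$ in the supremum norm if the domain is shrunk by $\sigma\ge C\eta$.

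Iterate $K\mapsto L-(\mathcal G(K)-K)$, starting at $L$. With a fixed loss of domain, the first correction is $O(\eta^2)$. Afterwards take $\sigma$ to be a large multiple of $\eta$. The corrections are halved at each step, and Cauchy estimates preserve the assumptions on $K$. Stop after $c/\eta$ steps.
\end{proof}

\subsection{Three estimates for analytic functions}

\textbf{(I) Interpolation.} Let $|h|\le B$ on $|s-s_0|\le\varrho$, and let $|h|\le\eta$ at $m$ distinct integers in $|s-s_0|\le\ell\le\varrho/10$. Then on the smaller disk
\[
|h|\le\eta\,(C\ell/m)^m+2B\,(3\ell/\varrho)^m .
\]
The first term bounds the Lagrange polynomial and the second Hermite's remainder.

\smallskip\noindent
\textbf{(II) Markov--Bernstein inequalities} \cite[Ch.~5]{BE}. If a polynomial $P$ of degree $d$ is bounded by $M$ on $[0,\ell]$, then on that interval
\[
|P'|\le CMd^2/\ell,\qquad |P''(s)|\le CM\min\Big(\frac{d^2}{s(\ell-s)},\frac{d^4}{\ell^2}\Big).
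\]

\noindent
\textbf{(III) Propagation of smallness.} Let $U\ge0$ be superharmonic and $2\pi$-periodic on $-\Lambda<\IM\om<1$, with $\Lambda\ge2$. If $U\ge A$ on a real interval of length $c_1$, then $U\ge c(c_1)A/\Lambda$ for $1-\Lambda\le\IM\om\le-1/2$. Indeed, harmonic measure gives $U\ge cA$ on $\IM\om=-1/2$, and one then compares with a linear function.

\section{Functional analytic set up for parabolic passages}\label{sec:setup}

\subsection{Broken orbits: a boundary value problem on a line}

The parabola of unit angular momentum has time $v$, radius $\rho_0$ and true anomaly $f_0$ given by
\[
v=\frac{\tau+\tau^3/3}2,\qquad \rho_0=\frac{1+\tau^2}2,\qquad e^{if_0}=\frac{1+i\tau}{1-i\tau}.
\]
These are holomorphic in the $v$-plane, cut along the imaginary axis beyond $\pm i/3$. For $(\G,\om)\in\mathcal D$, $|\IM\vp|\le1$ and complex $v_0$, the \emph{reference parabola} is
\[
r=\G^2\rho_0(v),\quad \vt=\om+f_0(v),\quad G=\G,\quad H=\Theta,\quad \Omega=\vp-t,
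\]
where $v=v_0+\G^{-3}t$ and $t$ is real.

Define $v_c=2/3+O(1/N)$ by $\G^2\rho_0(v_c)=N^2$. We take $v_0$ on, or close to, the \emph{contour} formed by the two segments from $v_c$ to $\pm i/3$. On the upper segment we put $d=|v_0-i/3|$ and require, with $D$ a large constant,
\begin{equation}\label{eq:d}
d\ge DN^{-3}(1+N/|\zeta|).
\end{equation}
Then
\[
\kappa:=N^{-4}\big(|\zeta|^2+|\zeta|^{-2}d^{-3/2}\big)=O(N^{-1/2}).
\]
On the lower segment, replace $i$ by $-i$ and $\zeta$ by $1/\zeta$.

\begin{lemma}[Broken orbits]\label{lem:broken}
There is a curve, holomorphic in $(\G,\om,\vp,v_0)$ and real for real parameters, which solves the equations of motion on the level $\mathcal C$ for $t<0$ and for $t>0$. Only $R$ and $H$ jump at $t=0$, and
\[
r(0)=\G^2\rho_0(v_0),\quad\Omega(0)=\vp,\quad G(-\infty)=\G,\quad\vt(+\infty)=\om+\pi,\quad E(\pm\infty)=0 .
\]
The quantities $\log r$, $G/\G$, $H/\G$, $\Omega$ and $\log R(0^\pm)$ differ from their reference values by $O(\kappa)$, and $\vt$ differs by $O(\kappa\log(2/d))$.
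\end{lemma}

\begin{proof}
Write $r=\G^2\rho$, $G=\G(1+g)$, $H=\Theta+\G h$ and $\W=\G^2W$. With $'=d/dv$,
\begin{gather*}
\rho''=(1+g)^2\rho^{-3}-\rho^{-2}-\W_\rho,\qquad \vt'=(1+g)\rho^{-2}+\W_g,\\
g'=-\W_\vt,\qquad(\Omega+t)'=\W_h,\qquad h'=-\W_\Omega .
\end{gather*}
Put $w=d+|v-v_0|$ and $p=|\rho_0|$. On the line, $|v-i/3|\asymp w$. For $w\le1$ we have $p\asymp|1+i\tau|\asymp w^{1/2}$ and $|1-i\tau|\asymp1$. For $w\ge1$ we have $p\asymp|1\pm i\tau|^2\asymp w^{2/3}$. Let
\[
\mu=N^{-2}\big(|\zeta|\,|1-i\tau|^{-2}+|\zeta|^{-1}|1+i\tau|^{-2}\big).
\]
By \eqref{eq:d}, $\mu$ is small. Consider a fixed small polydisk about the reference values of $(\rho/\rho_0,\vt,g,h,\Omega)$. On it $|e^{\pm i\vt}/r|\le C\mu$. Since the dipole term vanishes, $\W$ and its derivatives in these variables are $O(\mu^2/p)$. Moreover
\[
\int\mu^2p^{-1}|dv|=O(\kappa),\qquad \mu^2p^{-2}=O(\kappa p/w^2).
\]

The linearized radial equation has the solutions
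\[
y_1=\frac\tau{\rho_0},\qquad y_2=y_1\big(Y(\tau)-Y(\tau(v_0))\big),\qquad Y=\frac18\Big(-\frac1\tau+3\tau+\tau^3+\frac{\tau^5}5\Big).
\]
Their Wronskian is $1$, because $dY/dv=y_1^{-2}$. As $\tau(v_0)$ stays away from $0$, they satisfy
\[
|y_1|+w|y_1'|\le Cp/w,\qquad |y_2|+w|y_2'|\le Cw^2/p .
\]
Let $Q$ denote all the remaining terms in the equation for $\rho-\rho_0$. On the two half lines we set
\[
\rho-\rho_0=y_2\int_{\pm\infty}^vy_1Q\,dv-y_1\int_{v_0}^vy_2Q\,dv .
\]
If $|Q|\le Ap/w^2$, this gives $|\rho-\rho_0|+w|\rho'-\rho_0'|\le CAp$. Note that $p^{-3}+p^{-2}\le Cp/w^2$.

Integrate $g$ from $-\infty$, $\vt$ from $+\infty$, $\Omega+t$ from $t=0$, and $h$ from $\pm\infty$ on the respective half lines. For $\vt$ use $\int p^{-2}|dv|=O(\log(2/d))$. The linear couplings are triangular: $g$ enters $Q$, and both $g$ and $\rho$ enter $\vt$. All other terms have Lipschitz constant $O(\kappa\log^2N)$ in the supremum norm. Substituting in this order gives a contraction and the stated bounds. At both ends $E\to0$ and $H\to\Theta$, so both halves lie on the level $\mathcal C$.
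\end{proof}

\subsection{The action and its transport equation}

Write $G_+=G(+\infty)$ and $\om_-=\vt(-\infty)+\pi$, and let $[\,\cdot\,]$ denote the jump at $t=0$. Since $\dot E=-RW_r-GW_\vt/r^2$, both $E$ and $H-\Theta$ are $O(t^{-2})$. Hence the following limit exists:
\[
L=-2\pi\G-\lim_{T\to\infty}\Big(\int_{-T}^T\big(R\dot r+(G-\G)\dot\vt+(H-\Theta)\dot\Omega\big)dt-2rR\Big|_{-T}^T\Big).
\]
Temporarily replace $W$ by $\varsigma W$, with $0\le\varsigma\le1$. The first variation formula gives
\begin{equation}\label{eq:dL}
dL=[R]\,dr(0)+[H]\,d\vp-(G_+-\G)\,d\om+(\om-\om_-)\,d\G+\Big(\int W\,dt\Big)d\varsigma .
\end{equation}
The radial boundary term at infinity is $\delta(rR^2)/R$, which tends to zero because $rR^2=2+O(1/r)$. At $\varsigma=0$ we have $L=0$. So, if $W^\circ$ denotes $W$ along the reference parabola,
\begin{equation}\label{eq:mel}
L=\int W^\circ dt+O\big(N\kappa^2\log(2/d)\big)=O(N\kappa).
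\end{equation}

Put $u=\G^3v_0$. By \eqref{eq:dL}, $\partial_uL=[R]\rho_0'(v_0)/\G$ and $\partial_\vp L=[H]$. By \eqref{eq:jac}, $\frac12(R(0^+)+R(0^-))[R]=[H]-[W]$, and $[W]=O(\kappa)[H]$. Therefore
\begin{equation}\label{eq:tr}
\partial_uL=\nu\,\partial_\vp L,\qquad \nu=1+O(\kappa),
\end{equation}
with $\nu$ holomorphic. Both $L$ and $\nu$ have period $2\pi/k$ in $\vp$.

\subsection{The first harmonic}

With $I_k$ the modified Bessel function, define
\[
\mathcal B(y)=\sum_jm_je^{ik\alpha_j}I_k(k|a_j|y).
\]
By (A), infinitely many Taylor coefficients of $\mathcal B$ are nonzero. So $\mathcal B(y)/y^k$ is a transcendental entire function of $y^2$, of order at most $1/2$. By Hadamard's theorem, \emph{$\mathcal B$ has infinitely many zeros}.

\begin{proposition}[Harmonics of the action]\label{prop:harm}
At $v_0=v_c$ there is a holomorphic phase $\theta=\vp+\G^3v_c+\psi$, with $\psi=O(N^{-1/2})$ periodic in $\vp$, such that on $\mathcal D\times\{|\IM\vp|\le1/4\}$
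\[
L=L_0+L_+e^{ik\theta}+L_-e^{-ik\theta}+\Ot(\e^2).
\]
Here $L_0,L_\pm$ are holomorphic functions of $(\G,\om)$, and $L_0$ is $\pi$-periodic in $\om$. For real arguments, $\theta$ and $L_0$ are real and $L_+=\overline{L_-}$. Moreover
\begin{equation}\label{eq:up}
|e^{k\G^3/3}L_-|\le e^{CN(1+1/|\zeta|)} .
\end{equation}
If $\zeta/N$ stays in a fixed compact subset of the punctured unit disk, then
\begin{equation}\label{eq:bes}
e^{k\G^3/3}L_-=e^{\Xi}\Big(\mathcal B\big(\sqrt{\G^2-\Theta^2}/\zeta\big)+o(1)\Big),
\end{equation}
where $\Xi=O(N)$ is holomorphic.
\end{proposition}

\begin{proof}
\emph{Step 1: straightening.} Truncate the contour so that \eqref{eq:d} and its lower analogue hold. The function $\theta=\vp+u+\psi(u,\vp)$ solves \eqref{eq:tr} if
\[
\psi_u-\psi_\vp=(\nu-1)(1+\psi_\vp).
\]
For a right hand side $\sum q_n(u)e^{in\vp}$, take $\psi_n(u)=\int^ue^{in(u-u')}q_n(u')\,du'$. Integrate from the lower end if $n>0$, from the upper end if $n<0$, and from the vertex if $n=0$. Along the contour $\IM u$ is monotone and comparable to arc length, so $|n\psi_n|\le C\sup|q_n|$. We thus have a contraction for $\psi_\vp$ in the norm $\sum e^{|n|/2}\sup_u|\cdot|$, and $\psi-\psi_0=O(N^{-1/2})$. On the upper segment,
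\[
\psi_0=O\Big(N^3\int_d^1\kappa\Big)=O\big(N(1+1/|\zeta|)\big).
\]

\emph{Step 2: Fourier coefficients.} If $\Psi$ is a periodic solution of \eqref{eq:tr}, then $d\Psi\wedge d\theta=0$. Hence
\[
\Psi_n=\frac1{2\pi}\oint\Psi e^{-in\theta}d\theta
\]
does not depend on $u$. We evaluate it at the upper end if $n<0$ and at the lower end if $n>0$.

First truncate both segments at a fixed fraction of their length, with $d\asymp1/N$. This is allowed on all of $\mathcal D$, and it gives $|\Psi_n|\le C\sup|\Psi|\,(\e^{1/k}e^{CN^2})^{|n|}$. We define $\theta$, $L_0$ and $L_\pm=L_{\pm k}$ with this contour, and the expansion follows. The symmetries come from complex conjugation and from the invariance of $W$ under $(\vt,\Omega)\mapsto(\vt+\pi,\Omega+\pi)$.

A longer contour gives another phase $\theta'$. The difference $\theta'-\theta$ is a periodic solution of \eqref{eq:tr} with zero mean at the vertex, so it is $\Ot(\e)$ there. Also $L-L_0=\Ot(\e)$ at the vertex. So using $\theta'$ changes $L_-$ only by $\Ot(\e^2)$. Prolonging the upper segment up to equality in \eqref{eq:d} gives \eqref{eq:up}.

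\emph{Step 3: the limit.} If $|\zeta|\asymp N$, we may end the upper segment at $d\asymp N^{-3}$, where $\kappa=O(N^{-3/2})$. Put $s=u+t-i\G^3/3$. It runs over a horizontal line at a bounded distance below the real axis. By \eqref{eq:mel},
\[
e^{k\G^3/3}L_-=e^{ik\psi_0}\Big(\frac1{2\pi}\oint\!\!\int W^\circ e^{ik(s+\Omega)}ds\,d\Omega+O(N^{-1})\Big).
\]
For bounded $s$ we have $r^2\sim2i\G s$ and $re^{-i\vt}\sim2\G^2/\zeta$, while $e^{i\vt}/r\to0$. Put $\hat c=\Theta/\G$ and $n(\alpha)=\cos\alpha-i\hat c\sin\alpha$. Then
\[
\sqrt{2\G}\,W^\circ=(is)^{-1/2}-\sum_jm_j\Big(is-\frac\G\zeta|a_j|\,n(\Omega-\alpha_j)\Big)^{-1/2}+o(1).
\]
The error also tends to zero in $L^1(ds)$. Indeed, in the bound $\mu^2/p$, the first term of $\mu$ contributes $O(N^{-1/2})$ to the integral. The second gives a majorant $C|s|^{-5/2}$ for $|s|\le N^3$ and a negligible tail. Finally,
\begin{gather*}
\int(is-z)^{-1/2}e^{iks}ds=2\sqrt{\pi/k}\,e^{kz},\\
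\frac1{2\pi}\oint e^{zn(\alpha)+ik\alpha}d\alpha=\Big(\frac{1+\hat c}{1-\hat c}\Big)^{k/2}I_k\big(z\sqrt{1-\hat c^2}\big).
\end{gather*}
Absorbing the nonzero prefactors in $e^\Xi$ gives \eqref{eq:bes}.
\end{proof}

\section{Bounds on the averaged dynamics}\label{sec:avg}

\subsection{Zeroth harmonic: the secular Hamiltonian}

\begin{proposition}[Secular expansion]\label{prop:sec}
On $\mathcal D$,
\begin{gather}
L_0=K_0(\G)+\beta(\G)\cos2\om+O\big(N^{-7}Z^2(N^{-1}+Z^4N^{-4})\big),\label{eq:K}\\
K_0'(\G)=\tfrac{3\pi}4M_2\,\G^{-6}(N_c^2-\G^2)+O(N^{-7}).\label{eq:K0}
\end{gather}
Here $\beta=O(N^{-7})$, and if $N=N_c$ then $N^7\beta$ tends to a negative constant.
\end{proposition}

The proof is in Appendix \ref{app:sec}. Let $S$ be the map generated by $L_0$. Up to a constant, $L_0=O(N^{-4})$. So Lemma \ref{lem:nei} gives a Hamiltonian $K$, which also satisfies \eqref{eq:K}, whose time one map $\Phi$ is within $e^{-cN^4}$ of $S$. This error is smaller than any power of $\e$.

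For $x=(\G,\om)$, let $F(x)$ and $\theta(\vp,x)$ be the values of $L_-$ and $\theta$ at $(\G,\om')$, where $\om'$ is the angle of $S(x)$. Since $\om'-\om=O(N^{-4})$, the function $F$ satisfies \eqref{eq:up} and \eqref{eq:bes}. Put $F^*(x)=\overline{F(\overline x)}$, and let $\dot F$ be the derivative of $F$ along the flow of $K$.

From now on, real points $x$ satisfy $|\G-N|\le3/4$. We write $x(s)$ for the orbit of $x$ under $K$, and put
\[
f(s)=F(x(s)),\qquad \ell(x)=\Big\lfloor\frac{c_0}{|K_0'(\G)|+N^{-6}}\Big\rfloor,\qquad \e_x=e^{-k\G^3/3},
\]
with $c_0$ a small constant. Thus $cN^4\le\ell\le N^6$ and $\e_x=\e\,e^{O(N^2)}$.

By \eqref{eq:K}, the orbit extends to complex $|s|\le100\ell$. There $\om$ changes by at most $1/10$, and $\G$ by at most $1/N$. On that disk
\begin{equation}\label{eq:B}
|F(x(s))|,\ |F^*(x(s))|\le B:=\e_xe^{CN}.
\end{equation}
In the norm $|d\om|+N|d\G|$, the real flow has bounded derivative for times up to $N^6$.

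Call $x$ \emph{regular} if $\om$ changes by at least a fixed small $c_1>0$ along $x([0,\ell])$. This holds if $|K_0'(\G)|\ge CN^{-6}$. So all points are regular when $N\ne N_c$, and a point which is not regular has $\ell\ge cN^6$.

\subsection{First harmonic: variation along the level curves}

\begin{lemma}[$|F|$ is not constant]\label{lem:var}
If $x$ is regular, then on $[0,\ell]$
\[
\max|f|\ge\e_xe^{-N^{1.1}},\qquad \max|f|^2-\min|f|^2\ge\e^2e^{-N^{2.1}} .
\]
\end{lemma}

\begin{proof}
Fix a small constant $\eta_0$, and consider the annulus $-\log(\eta_0N)<\IM\om<1$. There $K-K_0=O(\eta_0^2N^{-5})$. Apply Rouch\'e's theorem to the equation $K(\G',\om)=K(x)$. If $N\ne N_c$, it has one root with $|\G'-\G|<1/4$. If $N=N_c$, it has two roots with $|\G'-N|<2$. These roots form a curve $\mathcal S$ with one or two sheets, which contains $x([0,\ell])$.

Choose zeros $y_1,y_2$ of $\mathcal B$ with $|y_1|\ge10/\eta_0$ and $|y_2|\ge100|y_1|$. Take two $\om$-disks, of a fixed small radius, centered where $\sqrt{N^2-\Theta^2}/\zeta=y_j$. If $N=N_c$, then $\mathcal S$ branches where $K(x)$ equals the critical value of $K(\cdot,\om)$. This value is
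\[
\mathrm{const}+\beta(N)\big(\cos2\om+O(\eta_0^2Z^2)\big),
\]
and its ranges on the two disks are disjoint. So in every case $\mathcal S$ is unbranched over one of the disks. By \eqref{eq:bes} and Rouch\'e's theorem, each sheet over the concentric disk of half the radius contains a zero of $F$. Each also contains a point where $|e^{k\G^3/3}F|\ge e^{-CN}$.

Now let $h$ be holomorphic on $\mathcal S$ with $|h|\le B_h$. Suppose $|h|\ge B_he^{-A}$ somewhere on each sheet over the smaller disk. We claim that
\[
\max_{x([0,\ell])}|h|\ge B_he^{-CA\log N}.
\]
Let $U(\om)$ be the sum of $\log(B_h/|h|)$ over the sheets. It is nonnegative and superharmonic, since the product of $h$ over the sheets is holomorphic. By the Poisson inequality, each summand has mean at most $3A$ on the boundary of the disk. So $U\le6A$ at some point there, and (III) proves the claim.

Take first $h=e^{k\G^3/3}F$. By \eqref{eq:up} we may use $A=CN$, which gives the first inequality. Next take $h=FF^*-\max|f|^2$. It is bounded by $\e^2e^{CN^2}$, and at a zero of $F$ its modulus is at least $\e^2e^{-CN^2}$. So we may use $A=CN^2$, which gives the second inequality.
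\end{proof}

\section{From broken orbits to true orbits}\label{sec:steer}

\subsection{One passage}

Put
\[
b=\e^{1.1},\qquad e_*=\e^{1.15},\qquad J(\vp,x)=2k\,\partial_\vp\theta\,\IM\big(F(x)e^{-ik\theta}\big).
\]
Note that $J$ has zero mean in $\vp$. The \emph{data} $(x,e)$ of an apocenter are the values of $(G,\om)$ and $E$ there. Let $\Sigma=\{r=N^2,\ R>0\}$ and $\mathcal T(e)=2\pi(-2e)^{-3/2}$.

\begin{proposition}[Return map]\label{prop:ret}
There are periodic functions $\lambda_\pm(\vp,x)=1+o(1)$, with derivatives $\Ot(1)$ and
\begin{equation}\label{eq:mean}
\oint(1/\lambda_+-1/\lambda_-)\,d\vp=\Ot(\e^{0.4}),
\end{equation}
for which the following holds. An orbit with data $(x,e)$, where $-2e_*\le e<0$, next crosses $\Sigma$ transversally, say with $\Omega=\vp$. Put
\[
e^+=\lambda_+(e/\lambda_--J).
\]
The orbit escapes if $e^+\ge\e^{1.9}$, and reaches another apocenter if $e^+\le-\e^{1.9}$. Whenever it reaches one, the new data satisfy
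\begin{gather}
e'=e^++\Ot(\e^2),\qquad x'=\Phi(x)+\Ot(\e),\notag\\
K(x')-K(x)=-2\RE\big(\dot F(x)e^{-ik\theta}\big)+\Ot(|J|+e_*).\label{eq:dK}
\end{gather}
In that case $-\Omega$ increases by $\mathcal T(e')+\Ot(|e'|^{-1/2})$ from this crossing to the next. Between the apocenters, $G=\G+O(N^{-3})$, $E=O(N^{-6})$ and $r\ge N^2/3$. If returning orbits converge to an escaping one, then their new data converge to a limit $(x',0)$.
\end{proposition}

The proof is in Appendix \ref{app:ret}.

\subsection{Steering}

Denote by $(x_n,e_n)$ the data of the successive apocenters of an orbit. Let $\chi_n$ be the value of $-\Omega$, lifted to $\mathbb R$, at the crossing of $\Sigma$ which follows apocenter $n$. Put
\[
\gamma(x)=2\,|\RE(\dot F\,\overline F)|/|F| .
\]

\begin{definition}[Beams]
A \emph{beam aimed at $x$} is a continuous family of orbits, indexed by $z\in[0,1)$, such that for some fixed $n$ we have $(x_n,e_n)\to(x,0)$ and $\chi_n\to\infty$ as $z\to1$.
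\end{definition}

\begin{definition}[Admissible sequences]
A sequence $x_n$ is \emph{admissible} if
\begin{equation}\label{eq:adm}
x_{n+1}=\Phi(x_n)+\Ot(\e),\qquad|K(x_{n+1})-K(x_n)|\le2|\dot F(x_n)|+\Ot(b),
\end{equation}
and each step $n$ is of one of two kinds.
\begin{itemize}
\item \emph{Steered}, with sign $\sigma=\pm1$: here $|F(x_n)|\ge b/3$ and $K(x_{n+1})-K(x_n)=\sigma\gamma(x_n)+\Ot(\e^{1.05})$.
\item \emph{Unsteered}: here $\min(|F(x_{n-1})|,|F(x_n)|)\le2b$.
\end{itemize}
\end{definition}

Consider a beam aimed at $x$, at apocenter $0$, with $|F(x)|\ge b/2$. Call an integer $n\ge1$ \emph{small} if $|f(n)|<b$; the integer $0$ is not small. Let $n_*\le\infty$ be the least $n\ge1$ such that neither $n-1$ nor $n$ is small.

\begin{lemma}[One move]\label{lem:move}
\emph{(a)} If $n_*>N^3$, then $|f|+|f'|=\Ot(b)$ on $[-1,n_*+1]$.

\emph{(b)} Suppose either that $n_*\le N^3$, or that $n_*\le N^{11}$ and $|\nabla K|^2\ge\e\,e^{-N^{2.6}}$ on $x([0,n_*])$. Let $\sigma=\pm1$. Then a compact subarc of the beam contains a beam aimed, at apocenter $n_*$, at a point $x'$ with $|F(x')|\ge b/2$. On its orbits $|x_0-x|\le\e^2$ and $x_0,\dots,x_{n_*}$ is admissible. Step $0$ is steered with sign $\sigma$, and the other steps are unsteered.
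\end{lemma}

\begin{proof}
(a) Let $m=\lfloor N^3/\sqrt{\log N}\rfloor$. Each point of $[-1,n_*+1]$ has $m$ small integers within distance $3m$. Apply (I) with $\ell=3m$ and $\varrho=cN^4$, and then the Cauchy estimate.

(b) \emph{Step 1: tracking.} We claim that any sequence satisfying \eqref{eq:adm} and $|x_0-x|\le\e^2$ has, for $n\le n_*$,
\begin{equation}\label{eq:track}
\begin{gathered}
x_n=x(n)+\Ot(\e^{0.1}),\qquad F(x_n)=f(n)+\Ot(\e^{1.2}),\\
J(\cdot,x_n)=J(\cdot,x(n))+\Ot(\e^{1.2}).
\end{gathered}
\end{equation}
If $n_*\le N^3$ this is clear, since then $x_n=x(n)+\Ot(\e)$.

Otherwise let $X$ be the Hamiltonian field of $K$, and let $Y=\nabla K/|\nabla K|^2$. Within distance $\e^{0.55}$ of the orbit, $|X|^{-1}=|Y|=\Ot(\e^{-1/2})$, and the Lie bracket of $X$ and $Y$ is $\Ot(\e^{-1})X$. Define coordinates $(h,s)$ by flowing from $x$ for time $h$ along $Y$, and then for time $s$ along $X$. Then
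\[
h=K-K(x),\qquad\partial_s=X,\qquad\partial_h=Y+\Ot(\e^{-1})X .
\]
So a jump of length $\Ot(\e)$ which changes $K$ by $\Ot(b)$ changes $s$ by $\Ot(\e^{0.1})$. After at most $N^{11}$ such jumps, $x_n$ lies within $\Ot(\e^{0.6})$ of a point $x(n+s_n)$ with $s_n=\Ot(\e^{0.1})$. Together with (a), this gives \eqref{eq:track}. It also gives $|\dot F(x_n)|\le\sup|f'|+\e^{1.5}$, so the next jump obeys the same bound. The claim follows by induction.

\emph{Step 2: target intervals.} We choose intervals $[\chi_n^-,\chi_n^+]$ for $0\le n<n_*$. Let $\tau_*=\mathcal T(-e_*)\asymp\e^{-1.725}$, and let $\bar\chi$ be very large.

Suppose $n$ is not small. Take an interval within $O(1)$ of $\bar\chi+n\tau_*$, around a zero of $J(-\chi,x(n))$. We require $|J|\le b/10$ on it, with the two values $\pm b/10$ at its ends. At a zero we have $Fe^{-ik\theta}=\pm|F|$, and both signs occur. For $n=0$ choose the sign for which $-2\RE(\dot Fe^{-ik\theta})=\sigma\gamma(x)$.

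Suppose $n$ is small, and let $n'<n<n''$ be the nearest integers which are not. Take
\[
\chi_n^\pm=\bar\chi+n\tau_*\pm\e^{-1.7}(n-n')(n''-n)+O(1).
\]
To fix the $O(1)$ terms, first omit them and define $\bar e_n^\pm=-e_*(1+o(1))$ by $\mathcal T(\bar e_n^\pm)=\chi_n^\pm-\chi_{n-1}^\pm$. By \eqref{eq:mean}, the function $\bar e_n^\pm(1/\lambda_+-1/\lambda_-)+J$ at $x(n)$ has mean $\Ot(\e^{1.55})$. Hence it is $\Ot(\e^{1.55})$ at some phase, and we place $-\chi_n^\pm$ at that phase. By \eqref{eq:track}, an orbit with $\chi_n=\chi_n^\pm$ then has
\begin{equation}\label{eq:bar}
e^+-\bar e_n^\pm=(\lambda_+/\lambda_-)(e_n-\bar e_n^\pm)+\Ot(\e^{1.2}).
\end{equation}

\emph{Step 3: shooting.} We construct nested compact arcs such that, on the $n$-th arc, $\chi_n$ stays in $[\chi_n^-,\chi_n^+]$ and takes the two extreme values at the ends. For $n=0$ such an arc exists by the definition of a beam. For $n\ge1$ we have $e_n=-e_*(1+o(1))$ on the $n$-th arc. On every arc $|J|=O(b)$, so Proposition \ref{prop:ret} gives \eqref{eq:adm} and Step 1 applies.

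Set $\chi_{n+1}=+\infty$ on escaping orbits. This makes $\chi_{n+1}$ continuous. For $n<n_*-1$ it suffices to show that it lies below $\chi_{n+1}^-$ at one end of the arc, and above $\chi_{n+1}^+$ at the other.

If $n$ is not small, then one end escapes. The other has $e^+\le-b/20$, so its flight time is $o(\tau_*)$.

If $n$ is small, consider the end where $\chi_n=\chi_n^-$. There $\chi_n-\chi_{n-1}\le\chi_n^--\chi_{n-1}^-$, so $e_n\le\bar e_n^-+\Ot(\e^2)$. By \eqref{eq:bar}, and since $\mathcal T'(-e_*)\asymp\e^{-2.875}$,
\[
\chi_{n+1}-\chi_n\le\chi_n^--\chi_{n-1}^-+\Ot(\e^{-1.675})<\chi_{n+1}^--\chi_n^- .
\]
The last inequality holds because the second difference of $\chi^-$ is $2\e^{-1.7}+O(1)$. At the other end all the inequalities are reversed.

The integer $n_*-1$ is not small. Follow the last arc from its returning end up to the first escaping orbit. By Proposition \ref{prop:ret}, a final part of this path is a beam, and $|F(x')|\ge b/2$ by \eqref{eq:track}.

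On the orbits of this beam $e_0,e_1=O(e_*)$, so $J=O(e_*)$ at step $0$. Thus $Fe^{-ik\theta}=\pm|F|+O(e_*)$. Since $|\dot F|e_*/|F|=\Ot(\e^{1.05})$, formula \eqref{eq:dK} shows that step $0$ is steered. For $1\le n<n_*$, either $n$ or $n-1$ is small.
\end{proof}

\subsection{The gain over a block}

A \emph{block} is an admissible sequence $x_0,\dots,x_\ell$ with $\ell=\ell(x_0)$. Put $\gamma_n=\gamma(x_n)$ at steered steps, and $\gamma_n=-2|\dot F(x_n)|$ at unsteered steps. If we steer with sign $\sigma$, then step $n$ increases $\sigma K$ by at least $\gamma_n-\Ot(\e^{1.05})$. Let
\[
\Delta=\e\,e^{-N^{2.2}},\qquad\Delta_0=\e\,e^{-N^{2.4}} .
\]

\begin{lemma}[Net gain]\label{lem:gain}
\emph{(a)} If $x_0$ is regular, then $\sum_{n<\ell}\gamma_n\ge\Delta$. Also $|F|\ge2\e^{1.05}$ at two consecutive integer times in $[0,\ell]$ on the orbit of $x_0$ under $K$.

\emph{(b)} If $\ell\ge N^{5.5}$, then $\sum_{n<\ell}\gamma_n\ge3|\gamma_0|-\Delta_0$.
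\end{lemma}

\begin{proof}
The block stays within $\Ot(\e)$ of the orbit of $x_0$. So we may compute with $f$, at a negligible cost $\Ot(\e^{1.9})$. Let $M=\max|f|$ on $[-1,\ell]$. Take $d=\lfloor N^{1.5}\rfloor$ in (a), and $d=\lfloor N^{2.5}\rfloor$ in (b). By \eqref{eq:B}, the Taylor polynomial of degree $d$ approximates $f$, with two derivatives, within $Be^{-d}$.

In (a) we have $M\ge Be^{-d/2}$ by Lemma \ref{lem:var}. In (b) we may assume this, since otherwise (II) gives $4\sum|\gamma_n|\le\Delta_0$. Since $d^2\log\ell=o(\ell)$, (II) gives
\begin{equation}\label{eq:oM}
\max|f'|+\sum_{n<\ell}\ \max_{[n-1,n+1]}|f''|=o(M).
\end{equation}
This proves the second statement of (a).

\emph{Case 1: $\min|f|\le M/2$.} If $|f|\le3b$ at two integers $n<n'$, then $|f'(n)|\le6b+\int_n^{n'}|f''|$. Apply this to successive such integers. By \eqref{eq:oM}, the sum of $|f'(n)|$ over all unsteered steps is $o(M)$. At a steered step, convexity of the modulus gives
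\[
\gamma_n/2\ge|f(n)|-|f(n\pm1)|-\max_{[n-1,n+1]}|f''| .
\]
At an unsteered step the same holds with $|f'(n)|$ on the left. Summing from a maximum of $|f|$ to a minimum gives $\sum\gamma_n\ge M-o(M)$. Since $\gamma_0=o(M)$, both (a) and (b) follow.

\emph{Case 2: $\min|f|>M/2$.} Then all steps are steered, and $\gamma_n=|h(n)|/|f(n)|$ with $h=(|f|^2)'$. The function $h$ extends holomorphically to $|s|\le50\ell$, with bound $B^2$.

In (a), Lemma \ref{lem:var} gives $\max|h|\ge\e^2e^{-N^{2.1}}/\ell$. Apply (I) with $m=\lceil N^{2.15}\rceil$. It shows that $|h(n)|\ge\e^2e^{-N^{2.17}}$ for some $0\le n<\ell$. This step alone gains $2\Delta$.

In (b), if $\max|h|\le B^2e^{-0.9d}$, then $3\gamma_0\le\Delta_0$. Otherwise apply (II) to the Taylor polynomial of $h$. It gives twenty integers in the block with $|h|\ge\frac12\max|h|$, so $\sum\gamma_n\ge5\gamma_0$.
\end{proof}

\section{Applications to the spatial restricted problems}\label{sec:app}

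\begin{theorem}[Prescribed angular momentum on every Jacobi level]\label{thm:main}
Assume \emph{(A)}, and let $0<\delta<\pi/2$. There is $G_*$ with the following property. Let $\mathcal C\in\mathbb R$, and let $G_1,G_2,\dots$ be any sequence with
\[
G_j\ge\max\Big(G_*,\ \frac{|\mathcal C|}{2\cos\delta}\Big).
\]
Then there are an orbit with Jacobi constant $\mathcal C$, defined for all $t\ge0$, and times $t_j\uparrow\infty$, such that $|G(t_j)-G_j|\le1$. For $t_j\le t\le t_{j+1}$, $G(t)$ stays within $2$ of the interval between $G_j$ and $G_{j+1}$. The orbit has infinitely many apocenters, and along it
\[
r\ge G^2/4,\qquad\cos\iota=\frac{\mathcal C}{2G}+O(G^{-7}).
\]
\end{theorem}

\begin{theorem}[Global diffusion in the CRTBP and the CRFBP]\label{thm:app}
Consider the spatial CRTBP or the spatial CRFBP, with any positive masses.
\begin{enumerate}
\item Every Jacobi level contains an orbit with infinitely many apocenters along which $G\to\infty$ and $\iota\to\pi/2$.
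\item Let $\delta>0$. Every level with $\mathcal C$ sufficiently large contains an orbit with $\liminf\iota<\delta$ and $\limsup\iota>\pi/2-\delta$. For $-\mathcal C$ sufficiently large, the same holds for $\pi-\iota$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We use the preceding sections with $\delta/2$ in place of $\delta$. The main point is the following statement.

\smallskip\noindent\emph{Claim. Suppose a beam is aimed at a point with $|F|\ge b/2$, and with $\G$ within $1/10$ of one of the values $N\pm1/2$. Then finitely many moves give a beam aimed at a point with $|F|\ge\e^{1.05}$, and with $\G$ within $1/10$ of the other value. Throughout, $|\G-N|\le3/4$.}
\smallskip

After each move we shrink the beam so that its orbits have as nearly the same past as we wish. We may therefore speak of one admissible sequence, and choose each sign according to its past.

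\emph{Step 1: $N\ne N_c$.} Here $K$ is monotone in $\G$, and $\G$ varies by $O(N^{-2})$ on a level curve. All points are regular, so Lemma \ref{lem:gain}(a) gives $n_*\le N^6$, and Lemma \ref{lem:move} always applies. Steer with a constant sign. Each block moves $K$ by at least $\Delta/2$ in the desired direction, and by $\Ot(\e)$ in all. So we reach the required level. By Lemma \ref{lem:gain}(a), the next block contains two consecutive points with $|F|\ge\e^{1.05}$. The second is the start of a move, and we stop there.

\emph{Step 2: the phase portrait for $N=N_c$.} By Proposition \ref{prop:sec}, $K$ has one saddle modulo $\pi$, near $(N,0)$. We can write
\[
U:=K(\text{saddle})-K=y^2-V(\om).
\]
Here $\partial_\G y\asymp N^{-5/2}$, and $V=|\beta(N)|(1-\cos2\om)+o(N^{-7})$ with two derivatives. This is a pendulum with time scale $N^6$. Orbits with $U>0$ rotate and keep the sign of $y$. On orbits with small $U<0$, the sign of $y$ changes at each approach to the saddle. Points with $U\ge-\e^{1/2}$ and $|\om-\pi/2|\le1/4$ modulo $\pi$ are regular. We show how to pass from $y<0$ to $y>0$; the converse is identical.

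While $U\ge\e^{0.9}$, a half turn in $\om$ takes at most $N^{10}$ steps and contains the start of a regular block. Lemma \ref{lem:move} applies, and by Lemma \ref{lem:gain} constant steering moves $U$ by at least $\Delta/2$ per half turn. So we can descend to $U\le2\e^{0.9}$ on the side $y<0$, and climb from there on the side $y>0$.

\emph{Step 3: near the separatrix.} Suppose $|U|\le3\e^{0.9}$. Let $\mathcal N$ be the $e^{-N^{2.5}}$-neighborhood of the saddle. In $\mathcal N$, and within one block of it, $|\dot F|\le\Delta_0$.

Suppose the sequence enters $\mathcal N$ with $|U|\ge\Delta/9$. For $N^{10}$ steps in $\mathcal N$, the value of $U$ changes by $o(\Delta)$. The distance to the saddle stays above $\e^{1/2+o(1)}$, so the jumps $\Ot(\e)$ are negligible. The sequence therefore leaves $\mathcal N$ within $N^{10}$ steps, along the branch dictated by the sign of $U$.

Call the part of the sequence between two visits to $\mathcal N$ a \emph{leg}. A leg has at most $N^{10}$ steps and contains a regular block. During a leg, choose each sign so as to push $U$ towards a target value $U_*$. Put $D_n=|U(x_n)-U_*|$. Call step $n$ a \emph{hit} if $U-U_*$ changes sign there, or if $D_n\le\e^{1.5}$. Up to errors $\Ot(\e^{1.05})$,
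\[
D_{n+1}\le|\gamma_n|\ \text{ at a hit},\qquad D_{n+1}\le D_n-\gamma_n\ \text{ otherwise}.
\]
Lemma \ref{lem:gain} now gives an alternative.
\begin{itemize}
\item If the leg has no hit, then $U-U_*$ keeps its sign and $D$ decreases by at least $\Delta/2$.
\item If it has a hit, cut the leg into blocks starting at the last one. By part (b), the first block makes up for that step, and each later block loses at most $\Delta_0$. An incomplete final block is close to $\mathcal N$ and negligible. So the leg ends with $D\le\Delta/100$.
\end{itemize}

Use $U_*=\Delta/8$ until a leg has a hit. All these legs end with $U\ge\Delta/9$, so $y$ stays negative. On the next leg use $U_*=-\Delta/8$. Initially $D<\Delta/2$, so there must be a hit. The leg ends with $U\le-\Delta/9$, and the following leg has $y>0$. On that leg use $U_*=\Delta/8$. For the same reason it ends with $U\ge\Delta/9$, so $y$ remains positive. From then on always steer $U$ upwards, gaining $\Delta/2$ per leg.

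It remains to check the hypothesis of Lemma \ref{lem:move}(b) for a move from $x$ with $n_*>N^3$. If $x([0,n_*])$ avoids $\mathcal N$, the gradient bound is clear. If $x\in\mathcal N$, we already know that $|U(x)|\ge\Delta/10$. In the remaining case, continue the sequence formally by the points $x(n)$ until it enters $\mathcal N$. By Lemma \ref{lem:move}(a) this continuation is admissible, with either sign. The estimates above apply to it and give $|U(x)|\ge\Delta/10$. So the gradient bound always holds. The orbit then meets a regular block within $3N^{10}$ steps, and hence $n_*\le N^{11}$. This proves the claim.

\emph{Step 4: concatenation.} The notion of a beam does not depend on the window. By Proposition \ref{prop:ret}, $|F(x)|$ is comparable, up to $\Ot(\e^2)$, to the largest energy loss of orbits with data close to $(x,0)$. So the condition $|F|\ge\e^{1.05}$ in one window implies $|F|\ge b/2$ in the adjacent one, and the claim can be iterated.

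Approximate each $G_j$ within $1/2$ by a point of $N_c+\frac12+\mathbb Z$. Join consecutive points by unit steps, going one step out and back if they coincide. By Lemma \ref{lem:var} there is $x$ near the first point with $|F(x)|\ge\e^{1.05}$. The orbits starting at an apocenter with $\Omega=0$ and data $(x,e)$, $e\uparrow0$, form a beam aimed at $x$.

Now apply the claim along the chosen path. Each beam lies in a compact subarc of the preceding one, so some orbit belongs to all of them. The remaining assertions follow from Proposition \ref{prop:ret} and \eqref{eq:jac}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:app}]
For two unequal masses the radii $|a_j|$ differ, and (A) holds with $k=1$. For two equal masses it holds with $k=2$. For Lagrange's triangle, $|a_1|^2=m_2^2+m_2m_3+m_3^2$ and cyclically, so $|a_i|^2-|a_j|^2=m_j-m_i$. Unless all three masses are equal, some primary is alone on its circle, and (A) holds with $k=1$. For three equal masses it holds with $k=3$.

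For the first statement, take $G_j\to\infty$ in Theorem \ref{thm:main}. For the second, assume $\delta<1$ and apply that theorem with $\delta/2$. Let $G_j$ alternate between $|\mathcal C|/(2\cos(\delta/2))$ and $|\mathcal C|/(2\sin(\delta/2))$.
\end{proof}

\begin{remark}[Scope]
Hypothesis \emph{(A)} also holds for any number of primaries if some circle about the center of mass carries exactly one of them. We prove nothing about the speed of the drift or the measure of the drifting orbits. The threshold $G_*$ depends on $\delta$, so on a fixed level we do not reach arbitrarily small inclinations.
\end{remark}

\appendix

\section{The secular expansion}\label{app:sec}

We prove Proposition \ref{prop:sec}. Take $v_0=v_c$, so that $\kappa\asymp N^{-4}Z^2$. By Proposition \ref{prop:harm}, the quantities $L-L_0$, $[H]$ and $[R]$ are $\Ot(\e)$. With $P_n$ the Legendre polynomials, the mean of $W$ over $\Omega$ is
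\[
\overline W=\frac{M_2}2\frac{P_2(q_3/r)}{r^3}-\frac{3M_4}8\frac{P_4(q_3/r)}{r^5}+\dots,\qquad q_3/r=\sin\iota\,\sin\vt .
\]
Let $K_0$ be the mean of $L_0$ over real $\om$. Average \eqref{eq:mel} over $\vp$, using $dt=r^2df_0/\G$ and $1/r=(1+\cos f_0)/\G^2$. This gives
\[
K_0=\tfrac\pi4M_2\,\G^{-3}(1-3\Theta^2/\G^2)+O(N^{-7}),
\]
and hence \eqref{eq:K0}.

For the dependence on $\om$ we compare with Vinti's potential. Let $a^2=-M_2/2$ and $r_\pm^2=q_1^2+q_2^2+(q_3\mp a)^2$, and put
\begin{gather*}
W_V=\frac1r-\frac1{2r_+}-\frac1{2r_-},\\
\mathcal I=G^2-a^2(p_1^2+p_2^2)-a\Big(\frac{q_3-a}{r_+}-\frac{q_3+a}{r_-}\Big).
\end{gather*}
The function $\mathcal I$ is the classical integral of the problem of two fixed centers. It commutes with $H$ and with $E+W_V$, so $\dot{\mathcal I}=\{\mathcal I,W-W_V\}$. Near the reference parabola, $\mathcal I=G^2+O(N^2\kappa/p)$. Hence
\[
G_+^2-\G^2=\int\{\mathcal I,\overline W-W_V\}\,dt+\int\{\mathcal I,W-\overline W\}\,dt+\Ot(\e).
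\]

The second integrand has zero mean in $\Omega$. In the variables of Lemma \ref{lem:broken}, $d/dv$ is the sum of $-\G^3\partial_\Omega$, the Kepler field, and a field of size $O(\kappa)$. The Kepler field preserves the property of having zero mean. Two integrations by parts therefore bound this integral by $CN^2(N^{-6}\kappa+N^{-3}\kappa^2)$. The boundary terms at $t=0$ are $\Ot(\e)$.

In the first integral the quadrupole terms cancel:
\[
\overline W-W_V=-A_4P_4(q_3/r)\,r^{-5}+\dots,\qquad A_4=\tfrac38M_4-\tfrac14M_2^2\ge\tfrac18M_4>0 .
\]
We drop the higher terms, replace $\mathcal I$ by $G^2$, and replace the orbit by the reference parabola. Each of these costs $O(N^2\kappa^3)$. With $s^2=1-\Theta^2/\G^2$,
\[
\int_{-\pi}^\pi(1+\cos f_0)^3P_4\big(s\sin(\om+f_0)\big)df_0=\mathrm{const}+\frac{15\pi}{32}s^2(6-7s^2)\cos2\om .
\]
Since $\partial_\om L=\G-G_+$, we obtain
\begin{gather*}
\partial_\om L_0=\beta\,\partial_\om\cos2\om+O\big(N^{-9}Z^2+N^{-10}Z^4+N^{-11}Z^6\big),\\
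\beta=-\tfrac{15\pi}{32}A_4\,s^2(6-7s^2)\,\G^{-7}.
\end{gather*}
Integration in $\om$ gives \eqref{eq:K}. At $\G=N_c$ we have $s^2=4/5$, so $\beta<0$.\qed

\section{The return map}\label{app:ret}

We prove Proposition \ref{prop:ret}.

\emph{Step 1: the far field.} For $r\ge10N^2$ we have $\dot R=-r^{-2}(1+O(N^2/r))$. On a stretch from radius $r_1$ to an apocenter $r_a\ge2r_1$, this gives
\[
R^2=2(1/r-1/r_a)(1+O(N^2/r)).
\]
On an escaping stretch it gives $R^2\ge1/r$. The derivatives of $G$, $\om$ and $\Omega+t$ are $O(r^{-3})$, and $\dot E=-RW_r-GW_\vt/r^2$. So on either stretch $E$ changes by $O(r_1^{-3})$, while $G$, $\om$ and $\Omega+t$ change by $O(r_1^{-3/2})$.

For $r\le10N^2$ the scaled motion is an $O(N^{-4})$ perturbation of a Kepler orbit. These facts give the crossing of $\Sigma$ and the bounds on $G$, $E$ and $r$. They give the flight time, because $r_a=-1/e'+O(N^2)$. Being uniform as $r_1\to\infty$, they also give the final convergence statement.

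\emph{Step 2: orbits near a broken orbit.} Take $v_0=v_c$, with $(\G,\om,\vp)$ in a fixed complex neighborhood of the real parameters. At $t=0^\pm$ add $h$ to $H$, keep $r,\vt,G,\Omega$ unchanged, and determine $R$ from \eqref{eq:jac}. Follow this solution for $\pm t\ge0$.

Let $V$ be a power of $2$, and put $h_V=cN^{-2}V^{-2/3}$. We claim that for complex $|h|\le h_V$ the solution exists up to $|t|=N^3V$, inside the polydisk of Lemma \ref{lem:broken}. For bounded $V$ this is regular perturbation theory.

Assume the claim up to $V$. Over the dyadic time interval ending at $N^3V'$, where $V'\le V$, the increment of $E$ is $O(N^{-6}V'^{-2})$. The increment of $(G,\om)$ is $O(N^{-3}V'^{-1})$. Apply Cauchy estimates to each increment on its own disk $|h|\le h_{V'}$, and sum. At time $\pm N^3V$, for $|h|\le h_{2V}$, we get
\begin{equation}\label{eq:dh}
\partial_hE=1+O(N^{-4}),\qquad\partial_h^2E=\Ot(1),\qquad\partial_h(G,\om)=\Ot(1).
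\end{equation}
At $h=0$ we have $E=O(N^{-6}V^{-2})$. So $|Er|=O(c)$ on the next dyadic interval. The relation $R^2=2E+2/r-G^2/r^2$ then keeps $r$ within a relative error $O(c)$ of its reference value. The other variables have integrable derivatives, and the induction closes.

Stop at $T=N^3V\asymp\e^{-1.2}$, where $h_V\asymp\e^{0.8}$. Define $\lambda_\pm=\partial_hE(\pm T)$ at $h=0$, and regard it as a function of $(\vp,x)$ in the same way as $\theta$. Then
\begin{equation}\label{eq:ET}
E(\pm T)=\lambda_\pm h+\Ot(h^2+T^{-2}).
\end{equation}
Also, $(G,\om)$ at time $\pm T$ differs from its limit along the broken orbit by $\Ot(|h|+T^{-1})$.

\emph{Step 3: proof of \eqref{eq:mean}.} The symplectic form takes the value $1$ on $(\partial_h,\partial_\vp)$ at $t=0$, and hence at $t=\pm T$. It equals $dE\wedge d\hat t+dG\wedge d\om+dH\wedge d\Omega$, where $\hat t$ is the osculating time from pericenter. At $h=0$ and $t=\pm T$, Cauchy estimates and Proposition \ref{prop:harm} give
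\begin{gather*}
\partial_\vp(E,H)=\Ot(T^{-2}),\qquad\partial_h(\hat t,\Omega)=\Ot(T^{5/3}),\\
\partial_\vp(G,\om)=\Ot(\e),\qquad\partial_hW=\Ot(T^{-4/3}).
\end{gather*}
With \eqref{eq:jac} and \eqref{eq:dh}, this yields $\lambda_\pm\,\partial_\vp(\hat t+\Omega)=1+\Ot(T^{-1/3})$. Since $\hat t+\Omega-\vp$ is periodic in $\vp$, the mean of $1/\lambda_\pm$ is $1+\Ot(\e^{0.4})$.

\emph{Step 4: conclusion.} For fixed $\vp$, the map $(\G,\om)\mapsto(G(0),\vt(0))$ is $O(N^{-3})$-close to $(\G,\om+f_0(v_c))$. So at its crossing the given orbit shares $r,\vt,G,\Omega$ with a unique broken orbit. It is the solution of Step 2 with a parameter $h^-$ in the past, and with $h^+=h^--[H]$ in the future.

By Step 1, $h^-=O(N^{-6})$. Take the largest $V\le T/N^3$ with $|h^-|\le h_{2V}$. Comparing \eqref{eq:dh} with Step 1 gives
\[
|h^-|\le2|e|+CN^{-6}V^{-2}.
\]
If $N^3V<T$, the last term is $O(|h^-|^3)$. Then $|h^-|\le3|e|$, which contradicts the maximality of $V$. So $N^3V=T$ and $h^-=O(e_*)$.

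By \eqref{eq:dL} and Proposition \ref{prop:harm}, $[H]=J+\Ot(\e^2)$. Now \eqref{eq:ET} and Step 1 give the statements about $e'$ and about escape.

Finally, $r(0)=N^2$ is constant. So by \eqref{eq:dL}, the two ends of the broken orbit are related by \eqref{eq:gen}, with $\vp$ held fixed. Holding $\theta$ fixed instead costs $\Ot(|[H]|)$. To first order, adding the first harmonic to $L_0$ precomposes $S$ with the time one map of $2\RE(F(x)e^{-ik\theta})$, with $\theta$ frozen. The remainder is $\Ot(\e^2)$, and $S$ preserves $K$ up to $e^{-cN^4}$. Steps 1 and 2 add an error $\Ot(|h^-|+|h^+|+T^{-1})$. This proves the formula for $x'$ and \eqref{eq:dK}.\qed

\begin{thebibliography}{99}
\bibitem{Ar} V. I. Arnold, Instability of dynamical systems with many degrees of freedom, \emph{Dokl. Akad. Nauk SSSR} 156 (1964), 9--12.
\bibitem{BE} P. Borwein, T. Erd\'elyi, \emph{Polynomials and Polynomial Inequalities}, Springer, 1995.
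\bibitem{CG} M. Capi\'nski, M. Gidea, Arnold diffusion, quantitative estimates and stochastic behavior in the three-body problem, arXiv:1812.03665.
\bibitem{CFG} A. Clarke, J. Fejoz, M. Guardia, Why are inner planets not inclined?, arXiv:2210.11311.
\bibitem{DGR} A. Delshams, M. Gidea, P. Rold\'an, Arnold's mechanism of diffusion in the spatial circular restricted three-body problem: a semi-analytical argument, \emph{Physica D} 334 (2016).
\bibitem{DKRS} A. Delshams, V. Kaloshin, A. de la Rosa, T. M. Seara, Global instability in the restricted planar elliptic three body problem, \emph{Comm. Math. Phys.} 366 (2019).
\bibitem{GMS} M. Guardia, P. Mart\'in, T. M. Seara, Oscillatory motions for the restricted planar circular three body problem, \emph{Invent. Math.} 203 (2016).
\bibitem{GP} M. Guardia, J. Paradela, Partially hyperbolic dynamics in the 3-body problem, arXiv:2512.02133.
\bibitem{GPS} M. Guardia, J. Paradela, T. M. Seara, A degenerate Arnold diffusion mechanism in the restricted 3-body problem, arXiv:2302.06973.
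\bibitem{HW} X. Hu, L. Wu, Hyperbolic horseshoes in the planar elliptic restricted three-body problem for all positive primary masses and eccentricities $0<e<1$, arXiv:2612.23487.
\bibitem{KM} S. Kepley, J. D. Mireles James, Chaotic motions in the restricted four body problem via Devaney's saddle-focus homoclinic tangle theorem, arXiv:1711.06932.
\bibitem{Lin} X.-B. Lin, Using Melnikov's method to solve Silnikov's problems, \emph{Proc. Roy. Soc. Edinburgh A} 116 (1990).
\bibitem{Mo} R. Moeckel, Generic drift on Cantor sets of annuli, \emph{Contemp. Math.} 292 (2002).
\bibitem{MM} M. Murray, J. D. Mireles James, Computer assisted proof of homoclinic chaos in the spatial equilateral restricted four body problem, arXiv:2212.00930.
\bibitem{Ne} A. I. Neishtadt, The separation of motions in systems with rapidly rotating phase, \emph{J. Appl. Math. Mech.} 48 (1984).
\bibitem{Sa} D. Sauzin, A new method for measuring the splitting of invariant manifolds, \emph{Ann. Sci. \'Ecole Norm. Sup.} 34 (2001).
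\bibitem{Vi} J. P. Vinti, New method of solution for unretarded satellite orbits, \emph{J. Res. Nat. Bur. Standards} 63B (1959).
\end{thebibliography}

\end{document}
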